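\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\FC}{FC}

\title[Choquet--Deny Theorem for $p$-Laplacians]{The Choquet--Deny Theorem for $p$-Laplacians on Countable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p\in(1,\infty)$, we determine the countable groups on which all bounded $p$-harmonic functions are constant for every symmetric generating probability measure. They are the groups without ICC quotients. On these groups even the non-negative $p$-harmonic functions are constant, with no assumption on the range or the decay of the measure.

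On every other amenable group, we construct measures whose Liouville property sets in at an arbitrarily prescribed value of $p$.
\\[4mm]
\noindent 2020 {\em Mathematics Subject Classification.} Primary 31C45; Secondary 31C20, 20F24, 43A07, 60J50
\end{abstract}

\maketitle

\section{Introduction}

An irreducible random walk on $\ZZ^d$ has no non-constant bounded harmonic functions, however heavy the tails of its steps may be. This theorem goes back to Blackwell \cite{Bla} and to Choquet and Deny \cite{CD}, and it holds on all countable abelian groups. A group on which this Liouville property holds for every step distribution is called a \emph{Choquet--Deny group}. This article identifies the groups which play the same role for the $p$-Laplacian.

The linear problem took six decades to solve. Nilpotent groups were treated by Dynkin and Malyutov \cite{DyM} and, for positive functions, by Margulis \cite{Mar}. Lin and Zaidenberg \cite{LZ} and Jaworski \cite{Jaw} reached all groups which have no quotient with infinite conjugacy classes (ICC). Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV} proved that there are no further Choquet--Deny groups, and Erschler and Kaimanovich \cite{EK} described which elements can act non-trivially on bounded harmonic functions. On the other hand, every amenable group carries at least one Liouville measure \cite{KV, Ros}.

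Much less is known for $p\neq2$. Holopainen and Soardi \cite{HS} showed that positive $p$-harmonic functions are constant on graphs of bounded degree with volume doubling and a Poincar\'e inequality. This covers Cayley graphs of virtually nilpotent groups; see \cite{AL} for an elementary approach on $\ZZ^d$. A general step distribution, however, gives a graph which is not locally finite and need not have any scaling behaviour. We have not seen the classification problem for $p\neq 2$ stated in print, and to our knowledge both of its implications were open. We prove both in Theorem~\ref{thm:main}: the class of groups is the same for all $p$.

The linear arguments rest on convolution powers, martingales and convex cones of solutions, none of which is available here. Neither can their conclusions be transferred from one exponent to another. Indeed, Theorem~\ref{thm:threshold} shows that for an individual measure the Liouville property can switch on at any given $p$.

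Our strategy is as follows. For the Liouville theorem, we maximize the quotient of a solution and one of its translates, as is familiar from the linear theory, cf.\ \cite{Mar, LS, LZ}. In the limit this produces a positive supersolution which is exponential along a finite conjugacy class. A ground state inequality with F{\o}lner sets as cut-offs then forces the exponent to vanish. For the converse, we use the switching elements of \cite{FHTV} and the nested words of \cite{EK}, and we replace the analysis of sample paths by an explicit subsolution. Measures which mix switching elements with F{\o}lner sets appear for $p=2$ in the work of Forghani and Frisch \cite{FoF}. For our measures of this kind, the subsolution and a test of Wiener type give matching conditions for every $p$.

Section~\ref{s:setting} contains the definitions, the main results and some tools. In Section~\ref{s:periods}, we prove the Liouville theorem. Section~\ref{s:necessary} is devoted to the construction of non-constant solutions and completes the classification. In Section~\ref{s:threshold}, we prove Theorem~\ref{thm:threshold}. An appendix recalls why switching elements exist.

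\section{Setting the Stage}\label{s:setting}

\subsection{Discrete $p$-Laplacians on Groups}

Let $G$ be a countable group with identity $e$. A \emph{step distribution} is a probability measure $\mu$ on $G$ such that $\mu(s)=\mu(s^{-1})$ for all $s$ and $\supp\mu$ generates $G$. It defines a connected graph on $G$ with edge weights $b(x,y)=\mu(x^{-1}y)$.

Let $p\in(1,\infty)$ and $\phi(t):=|t|^{p-1}\sgn t$. On the space
\[ \FF_p:=\Big\{f\colon G\to\RR : \sum_{s\in G}\mu(s)|f(x)-f(xs)|^{p-1}<\infty \text{ for all } x\in G\Big\}, \]
which contains all bounded functions, the \emph{$p$-Laplacian} acts by
\[ \Delta_pf(x):=\sum_{s\in G}\mu(s)\,\phi\big(f(x)-f(xs)\big). \]
A function $f\in\FF_p$ is \emph{$p$-harmonic}, \emph{$p$-superharmonic} or \emph{$p$-subharmonic} if $\Delta_pf=0$, $\Delta_pf\geq0$ or $\Delta_pf\leq0$ on $G$, respectively. These notions are preserved by left translations $f\mapsto f(g\,\cdot)$, by positive multiples and by adding constants. They do not change if $\mu$ is multiplied by a positive number, so we may also work with finite measures.

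We call $\mu$ \emph{$p$-Liouville} if all bounded $p$-harmonic functions are constant, and \emph{strongly $p$-Liouville} if all non-negative ones are. An element $g\in G$ is a \emph{period} of $f$ if $f(gx)=f(x)$ for all $x\in G$.

\subsection{Conjugacy Classes}\label{ss:conj}

A non-trivial group is \emph{ICC} if every element other than $e$ has an infinite conjugacy class. Consider the normal subgroups $N$ of $G$ for which $G/N$ is ICC or trivial. This family is closed under arbitrary intersections. Its smallest member is the \emph{FC-hypercentre} $\FC_\infty(G)$. Thus, $G$ has no ICC quotient if and only if $\FC_\infty(G)=G$.

Such a group is amenable. Indeed, a finite conjugacy class generates a virtually abelian normal subgroup, so the quotient of any group by its amenable radical is ICC or trivial. Moreover, a finitely generated group has no ICC quotient if and only if it is virtually nilpotent \cite{DuM, McL}.

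\subsection{Main Results}

Our first result is the classification. For $p=2$, the equivalence of (i) and (iii) is due to \cite{Jaw, FHTV}.

\begin{theorem}\label{thm:main}
Let $G$ be a countable group and $p\in(1,\infty)$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item Every step distribution on $G$ is $p$-Liouville.
\item Every step distribution on $G$ is strongly $p$-Liouville.
\item The group $G$ has no ICC quotient.
\end{enumerate}
If $G$ is finitely generated, these conditions hold if and only if $G$ is virtually nilpotent.
\end{theorem}

In particular, (ii) holds on $\ZZ^d$ for arbitrary long-range weights, which may be anisotropic or lacunary and need not have any moment. We derive Theorem~\ref{thm:main} from a more precise statement about arbitrary groups, whose linear counterpart for bounded functions can be found in \cite{EK}.

\begin{theorem}\label{thm:periods}
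Let $G$ be a countable group.
\begin{enumerate}[label=(\alph*)]
\item For every step distribution and every $p\in(1,\infty)$, the elements of $\FC_\infty(G)$ are periods of all bounded $p$-harmonic functions. If $G$ is amenable, they are periods of all non-negative $p$-harmonic functions.
\item There is a step distribution with full support and finite entropy such that, for every $p\in(1,\infty)$ and every $g\notin\FC_\infty(G)$, some bounded $p$-harmonic function does not have $g$ as a period.
\end{enumerate}
\end{theorem}

Although the class of groups does not depend on $p$, the behaviour of a single measure does. This happens on every amenable group on which Theorem~\ref{thm:main} does not exclude it.

\begin{theorem}\label{thm:threshold}
Let $G$ be a countable amenable group with an ICC quotient, and let $(\eta_j)_{j\geq0}$ be a non-increasing sequence in $[0,1]$. There is a step distribution $\mu$ with full support such that, for all $p\in(1,\infty)$,
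\[ \mu \text{ is $p$-Liouville}\quad\iff\quad\sum_{j\geq0}\eta_j^{1/(p-1)}=\infty. \]
In particular, for every $p_0\in(1,\infty)$, both $[p_0,\infty)$ and $(p_0,\infty)$ occur as the set of exponents for which a step distribution on $G$ is $p$-Liouville.
\end{theorem}

Taking $\eta_j=1$, and using Theorem~\ref{thm:main} for groups without ICC quotients, we obtain a non-linear form of the theorem of Kaimanovich--Vershik and Rosenblatt.

\begin{corollary}
Every countable amenable group carries a step distribution with full support which is $p$-Liouville for all $p\in(1,\infty)$.
\end{corollary}

\subsection{Toolbox}

\subsubsection{Harnack's inequality and Perron's method}
The next two lemmas are standard. We include the proofs since our graphs are not locally finite.

\begin{lemma}[Local Harnack inequality]\label{lem:harnack}
There are constants $C_g<\infty$, $g\in G$, such that every $p$-superharmonic $u\geq0$ satisfies, for all $x,g\in G$,
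\[ \sum_{s\in G}\mu(s)|u(x)-u(xs)|^{p-1}\leq2u(x)^{p-1}\qquad\text{and}\qquad u(xg)\leq C_gu(x). \]
Moreover, finite pointwise limits of such functions are $p$-superharmonic.
\end{lemma}
\begin{proof}
The positive terms in $\Delta_pu(x)$ add up to at most $u(x)^{p-1}$. Since $\Delta_pu(x)\geq0$, so do the absolute values of the negative terms. This gives the first inequality, and also $u(xs)\leq(1+\mu(s)^{-1/(p-1)})u(x)$ for $s\in\supp\mu$. Every $g$ is a product of such elements $s$. The last claim follows from Fatou's lemma and the bound $\phi(u(x)-u(xs))\leq u(x)^{p-1}$.
\end{proof}

In particular, such a function is either strictly positive or identically zero.

\begin{lemma}[Perron's method]\label{lem:perron}
Let $v\leq w$ be bounded, with $v$ $p$-subharmonic and $w$ $p$-superharmonic. Then there is a $p$-harmonic function $u$ with $v\leq u\leq w$.
\end{lemma}
\begin{proof}
For bounded $f$, let $Tf(x)$ be the unique zero of the continuous, strictly increasing function $t\mapsto\sum_s\mu(s)\phi(t-f(xs))$. The map $T$ preserves order, and $\Delta_pf(x)$ has the sign of $f(x)-Tf(x)$. Let $u$ be the supremum of all $f$ with $v\leq f\leq w$ and $f\leq Tf$. Then $u\leq Tu\leq Tw\leq w$ and $Tu\leq T(Tu)$. Hence $Tu$ is one of the functions $f$, and $Tu=u$.
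\end{proof}

\subsubsection{A ground state inequality}
The following estimate is the form which the non-linear ground state representation \cite{FS, Fis} takes for characteristic functions. Set
\[ \psi(t):=(e^t-1)^{p-1}-(1-e^{-t})^{p-1}=(1-e^{-t})^{p-1}\big(e^{(p-1)t}-1\big),\qquad t\geq0. \]
This function is strictly increasing and $\psi(0)=0$.

\begin{lemma}[Ground state inequality]\label{lem:GS}
Let $v>0$ be $p$-superharmonic and let $F\subseteq G$ be finite. Then
\[ \frac12\sum_{x,y\in F}b(x,y)\,\psi\Big(\Big|\log\frac{v(y)}{v(x)}\Big|\Big)\leq\sum_{s\in G}\mu(s)\,|Fs\setminus F|. \]
\end{lemma}
\begin{proof}
We have
\[ 0\leq\sum_{x\in F}\frac{\Delta_pv(x)}{v(x)^{p-1}}=\sum_{x\in F}\sum_{y\in G}b(x,y)\,\phi\Big(1-\frac{v(y)}{v(x)}\Big). \]
For $y\notin F$, we bound the value of $\phi$ by $1$. For $y\in F$, we pair $(x,y)$ with $(y,x)$ and use $\phi(1-e^t)+\phi(1-e^{-t})=-\psi(|t|)$.
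\end{proof}

\subsubsection{Switching elements}
The next lemma was proved in \cite{FHTV} for amenable groups and in \cite{EK} in general. A short proof is given in the appendix.

\begin{lemma}[Switching elements]\label{lem:switch}
Let $Q$ be an ICC group and let $B\subseteq Q$ be finite and symmetric with $e\in B$. There is $\sigma\in Q$ such that, for all $a,a',c,c'\in B$ and $\tau,\tau'\in\{\sigma,\sigma^{-1}\}$,
\begin{enumerate}[label=(\alph*)]
\item $a\tau c\notin B$,
\item $a\tau c=a'\tau'c'$ implies $a=a'$.
\end{enumerate}
\end{lemma}
We call such an element \emph{switching for $B$}.

\section{On the Periods of $p$-Harmonic Functions}\label{s:periods}

We first show that a positive supersolution on an amenable group is almost constant somewhere. Then we produce, from any solution, a supersolution which is exponential along a given finite conjugacy class. The two facts are compatible only if the elements of this class are periods.

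\begin{lemma}[Flat spots]\label{lem:flat}
Let $G$ be amenable, $v>0$ be $p$-superharmonic and $K\subseteq G$ be finite and non-empty. Then
\[ \inf_{x\in G}\max_{g\in K}\Big|\log\frac{v(xg)}{v(x)}\Big|=0. \]
\end{lemma}
\begin{proof}
Suppose that the infimum is $c>0$. Choose a finite set $S\subseteq\supp\mu$ and $\ell\geq1$ such that $K$ is contained in the set $P$ of products of at most $\ell$ elements of $S$. For each $x\in G$, there are then $y,y'\in xP$ with $y^{-1}y'\in S$ and $|\log v(y')-\log v(y)|\geq c/\ell$. A given $y$ lies in $xP$ for exactly $|P|$ elements $x$. Thus, Lemma~\ref{lem:GS} yields for all finite $F$
\[ \frac{\psi(c/\ell)\min_S\mu}{2|P|}\,\big|\{x\in F:xP\subseteq F\}\big|\leq\sum_{s\in G}\mu(s)|Fs\setminus F|. \]
Divide by $|F|$ and let $F$ run through a right F{\o}lner sequence. The left-hand side has a positive limit, while the right-hand side tends to zero by dominated convergence. This is a contradiction.
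\end{proof}

In the following limit, mass may escape through the long edges, so the limit function need not be $p$-harmonic. We therefore apply the comparison argument along the sequence itself.

\begin{proposition}[An exponential supersolution]\label{prop:exp}
Let $u>0$ be $p$-harmonic and let $z\in G$ have a finite conjugacy class $K$. Then
\[ \lambda:=\sup_{x\in G}\frac{u(zx)}{u(x)}<\infty. \]
Moreover, there are $z'\in K$ and a $p$-superharmonic function $v>0$, which is a pointwise limit of functions $u(x_n\,\cdot)/u(x_n)$, such that
\[ v(z'x)=\lambda v(x),\qquad x\in G. \]
\end{proposition}
\begin{proof}
Since $zx=x(x^{-1}zx)$, Lemma~\ref{lem:harnack} gives $\lambda\leq\max_{g\in K}C_g$. Choose $x_n$ with $u(zx_n)/u(x_n)\to\lambda$ and set $u_n:=u(x_n\,\cdot)/u(x_n)$. Then $C_{x^{-1}}^{-1}\leq u_n(x)\leq C_x$. After passing to a subsequence, $z':=x_n^{-1}zx_n$ does not depend on $n$, and $u_n$ converges pointwise to a $p$-superharmonic function $v>0$.

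The functions $\lambda u_n$ and $h_n:=u_n(z'\,\cdot)=u(zx_n\,\cdot)/u(x_n)$ are $p$-harmonic, and $r_n:=\lambda u_n-h_n\geq0$ by the definition of $\lambda$. The limit $r:=\lambda v-v(z'\,\cdot)$ vanishes at $e$. As $\supp\mu$ generates $G$, it suffices to show that $r(x)=0$ implies $r(xs)=0$ for all $s\in\supp\mu$.

Let $r(x)=0$ and write $a_n(s):=h_n(x)-h_n(xs)$. The identity $\Delta_p(\lambda u_n)(x)=\Delta_ph_n(x)$ can be rearranged as
\begin{multline}\label{eq:compare}
\sum_{s}\mu(s)\Big[\phi\big(a_n(s)+r_n(x)\big)-\phi\big(a_n(s)+r_n(x)-r_n(xs)\big)\Big]\\
=\sum_s\mu(s)\Big[\phi\big(a_n(s)+r_n(x)\big)-\phi\big(a_n(s)\big)\Big].
\end{multline}
By continuity and homogeneity of $\phi$, for every $\ep>0$ there is $M_\ep$ with
\[ |\phi(a+t)-\phi(a)|\leq\ep|a|^{p-1}+M_\ep|t|^{p-1},\qquad a,t\in\RR. \]
By Lemma~\ref{lem:harnack}, the right-hand side of \eqref{eq:compare} is therefore at most $2\ep h_n(x)^{p-1}+M_\ep r_n(x)^{p-1}$. Since $h_n(x)$ is bounded, $r_n(x)\to0$ and $\ep$ is arbitrary, it tends to zero. All terms on the left-hand side are non-negative, so each of them tends to zero. For $s\in\supp\mu$ and $a:=\lim_na_n(s)$, this means $\phi(a)=\phi(a-r(xs))$, that is, $r(xs)=0$.
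\end{proof}

\begin{corollary}[Finite classes are periods]\label{cor:FC}
Let $z\in G$ have a finite conjugacy class and let $u$ be $p$-harmonic. If $u$ is bounded, or if $u\geq0$ and $G$ is amenable, then $z$ is a period of $u$.
\end{corollary}
\begin{proof}
After adding a constant, we have $\inf u>0$. Take $K,\lambda,z'$ and $v$ from Proposition~\ref{prop:exp}. If $u$ is bounded, then so is $v$, and $v((z')^n)=\lambda^n$ for all $n\in\ZZ$ forces $\lambda=1$. If $G$ is amenable, note that for every $x$ the element $g=x^{-1}z'x\in K$ satisfies $v(xg)/v(x)=\lambda$. Hence $\lambda=1$ by Lemma~\ref{lem:flat}. In both cases $u(z\,\cdot)\leq u$. The same argument for $z^{-1}$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}~(a)]
Let $\HH$ be the set of bounded $p$-harmonic functions or, if $G$ is amenable, the set of non-negative ones. Let $N$ be the group of their common periods. It is normal because $\HH$ is invariant under left translations. Every $u\in\HH$ descends to a function $\bar u$ on $G/N$, which is $p$-harmonic for the image of $\mu$.

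Suppose that $zN$ has a finite conjugacy class in $G/N$. Corollary~\ref{cor:FC}, applied on $G/N$, shows that $zN$ is a period of each $\bar u$. Thus $z\in N$. So $G/N$ is ICC or trivial, and $\FC_\infty(G)\subseteq N$.
\end{proof}

\begin{remark}
The statement on non-negative functions fails without amenability. Take $p=2$ and the simple random walk on the product of the free group of rank two with $\ZZ$. Let $h$ be a Busemann function on the $4$-regular tree and $\lambda+\lambda^{-1}=6-2\sqrt3$. Then $(x,n)\mapsto3^{-h(x)/2}\lambda^n$ is positive and harmonic, but it is not invariant under the centre.
\end{remark}

\section{The Condition on Quotients is Necessary}\label{s:necessary}

In this section and the next, we assume that $Q:=G/\FC_\infty(G)$ is non-trivial, and hence ICC. Let $\pi\colon G\to Q$ be the quotient map. We fix a non-increasing sequence $(\eta_j)_{j\geq0}$ in $[0,1]$ and an enumeration $g_1,g_2,\dots$ of $G$.

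\subsection{Construction of the Measure}

For $k\geq1$, set $L_k:=2^k$ and $j(k):=\lfloor\log_2k\rfloor$. We define finite symmetric sets $S_k\ni e$ recursively, starting from $S_1=\{e\}$. Given $S_k$, let
\[ B_k:=S_k^{L_k}, \]
and for $x\in B_k$ let $|x|_k\leq L_k$ be the word length of $x$ with respect to $S_k$. Choose $\sigma_k\in G$ such that $\pi(\sigma_k)$ is switching for $\pi(B_k)$. If $k=2^j$, choose also a non-empty finite set $F_j\subseteq G$. When $G$ is amenable, we require that
\begin{equation}\label{eq:folner}
|xF_j\cap F_j|\geq\tfrac34|F_j|,\qquad x\in B_{2^j},
\end{equation}
and otherwise we take $F_j=\{e\}$. Let $A_k$ consist of $e$, $\sigma_k^{\pm1}$, $g_k^{\pm1}$ and, if $k=2^j$, the elements of $F_j\cup F_j^{-1}$. Finally, put
\[ S_{k+1}:=B_kA_kB_k. \]
Then $S_k\subseteq B_k\subseteq S_{k+1}$, and these sets exhaust $G$.

For a finite non-empty set $E$, let $\rho_E:=(1_E+1_{E^{-1}})/(2|E|)$, which is a symmetric probability measure. We define
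\begin{equation}\label{eq:mu}
\mu:=\sum_{j\geq0}\mu_j,\qquad\mu_j:=2^{-j}\eta_j\,\rho_{F_j}+\sum_{k=2^j}^{2^{j+1}-1}\Big(4^{-j}\rho_{\{\sigma_k\}}+8^{-j}\rho_{\{g_k\}}\Big).
\end{equation}
This measure is symmetric, has full support and does not depend on $p$. We have $\mu_j(G)\leq3\cdot2^{-j}$ and $\mu(G)\leq6$, and we do not normalize.

We say that the terms of \eqref{eq:mu} containing $\sigma_k$ and $g_k$ have \emph{level} $k$, and that the term containing $F_j$ has level $2^j$. Terms of level $k$ are supported in $A_k$. In particular, all terms of level less than $k$ are supported in $S_k$.

\subsection{Proof of Necessity}

Fix $n\geq1$ and define
\[ \Omega_{n-1}:=\{e\},\qquad\Omega_k:=\Omega_{k-1}\cup\Omega_{k-1}\{\sigma_k,\sigma_k^{-1}\}B_k\quad\text{for }k\geq n, \]
as well as $\Omega:=\bigcup_k\Omega_k$. These are the nested words of \cite{EK}. We show that $\Omega$ is disjoint from suitable translates and supports a bounded subsolution. That two disjoint sets of this kind, called massive, yield a non-constant solution is a classical principle; see \cite{Hao} for $p$-Laplacians on locally finite graphs.

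\begin{lemma}[Disjoint translates]\label{lem:disjoint}
For all $g\in B_n$ and $k\geq n$, we have $g\Omega_{k-1}\subseteq B_k$. If moreover $\pi(g)\neq e$, then $\Omega\cap g\Omega=\emptyset$.
\end{lemma}
\begin{proof}
The first claim follows by induction from $B_kA_kB_k\subseteq B_{k+1}$. For the second, we show by induction that $\pi(\Omega_k)\cap\pi(g\Omega_k)=\emptyset$. This is clear for $k=n-1$. Let $k\geq n$ and let $q$ lie in the intersection. If $q\in\pi(B_k)$, then $q\in\pi(\Omega_{k-1})\cap\pi(g\Omega_{k-1})$ by Lemma~\ref{lem:switch}~(a). Otherwise,
\[ q=a\tau c=a'\tau'c' \]
with $a\in\pi(\Omega_{k-1})$, $a'\in\pi(g\Omega_{k-1})$, $c,c'\in\pi(B_k)$ and $\tau,\tau'\in\{\pi(\sigma_k)^{\pm1}\}$. Then $a=a'$ by Lemma~\ref{lem:switch}~(b). Both cases contradict the induction hypothesis.
\end{proof}

\begin{proposition}[A bounded subsolution]\label{prop:sub}
Assume that $\sum_j\eta_j^{1/(p-1)}<\infty$. For all sufficiently large $n$, there is a $p$-subharmonic function $v\colon G\to[0,1]$ which vanishes outside $\Omega$ and satisfies $\sup v=1$.
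\end{proposition}
\begin{proof}
Let $n$ be so large that $6L_k^{1-p}\leq4^{-j(k)}$ for all $k\geq n$. By assumption, the numbers
\[ \ep_j:=\sum_{i\geq j}\big(8\cdot2^{-i}+4\eta_i\big)^{1/(p-1)} \]
are finite and decrease to zero. Let $v(x)$ be the maximum of $0$ and all the numbers
\begin{equation}\label{eq:v}
1-\ep_{j(k)}-\frac{|c|_k}{L_k},\qquad\text{where } x=a\sigma_k^{\pm1}c,\ \ k\geq n,\ \ a\in\Omega_{k-1},\ \ c\in B_k.
\end{equation}
Such a representation implies $x\in B_{k+1}\setminus B_k$. Hence $k$ is determined by $x$, and there are only finitely many representations. Clearly, $0\leq v\leq1$ and $v=0$ outside $\Omega$. Since $v(\sigma_k)\geq1-\ep_{j(k)}$ for $k\geq n$, we have $\sup v=1$.

If $v(x)=0$, then $\Delta_pv(x)\leq0$. So let $v(x)>0$, take a representation which attains the maximum in \eqref{eq:v}, and write $j=j(k)$. Then $|c|_k<L_k$ and $v(x)\leq1-\ep_j$. We split the terms of \eqref{eq:mu} into three groups.

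First, consider the terms of level less than $k$. For $s\in S_k$, we have $xs=a\sigma_k^{\pm1}(cs)$ with $|cs|_k\leq|c|_k+1\leq L_k$. Thus $v(x)-v(xs)\leq1/L_k$, and these terms contribute at most $6L_k^{1-p}\leq4^{-j}$ to $\Delta_pv(x)$.

Next, let $s=\sigma_l^{\pm1}$ with $l>k$. As $x\in\Omega_{l-1}$, we have $v(xs)\geq1-\ep_{j(l)}\geq v(x)$. So all terms containing such a $\sigma_l$ contribute non-positively. Those with $j(l)=j+1$ have total mass $2^{-j-1}$ and contribute at most
\[ -2^{-j-1}(\ep_j-\ep_{j+1})^{p-1}=-4\cdot4^{-j}-2^{1-j}\eta_j. \]

The remaining terms are the one containing $\sigma_k$, those containing $g_l$ with $l\geq k$, and those containing $F_i$ with $2^i\geq k$. Since $(\eta_i)$ is non-increasing, their total mass is at most
\[ 4^{-j}+\sum_{i\geq j}\big(4^{-i}+2^{-i}\eta_i\big)\leq3\cdot4^{-j}+2^{1-j}\eta_j. \]
This also bounds their contribution, because $v(x)-v(xs)\leq1$. Adding the three estimates gives $\Delta_pv(x)\leq0$.
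\end{proof}

\begin{corollary}[Non-constant solutions]\label{cor:nonconstant}
Assume that $\sum_j\eta_j^{1/(p-1)}<\infty$ and let $g\notin\FC_\infty(G)$. Then there is a $p$-harmonic function $u\colon G\to[0,1]$ which does not have $g$ as a period.
\end{corollary}
\begin{proof}
Take $n$ and $v$ as in Proposition~\ref{prop:sub}, with $n$ so large that $g\in B_n$. The function $w:=1-v(g^{-1}\,\cdot)$ is $p$-superharmonic, and $v\leq w$ by Lemma~\ref{lem:disjoint}. Lemma~\ref{lem:perron} provides a $p$-harmonic $u$ with $v\leq u\leq w$. At a point $x$ with $v(x)>\frac12$, we obtain
\[ u(gx)\leq1-v(x)<\tfrac12<u(x).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}~(b)]
If $\FC_\infty(G)=G$, any step distribution with full support and finite entropy will do. Otherwise, take $\eta_j=0$ in \eqref{eq:mu} and normalize. The result is a mixture of measures on at most two points, with weights of order $k^{-2}$ and $k^{-3}$, so it has finite entropy. Corollary~\ref{cor:nonconstant} applies for every $p$.
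\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (iii) holds, then $G$ is amenable and $\FC_\infty(G)=G$, so (ii) follows from Theorem~\ref{thm:periods}~(a). Adding a constant to a bounded function shows that (ii) implies (i). By Theorem~\ref{thm:periods}~(b), (i) implies (iii). The finitely generated case follows from Subsection~\ref{ss:conj}.
\end{proof}

\section{A Critical Exponent for the Liouville Property}\label{s:threshold}

Let $G$ now be amenable and let $\mu$ be given by \eqref{eq:mu}. We show that the summability condition in Corollary~\ref{cor:nonconstant} is sharp. The next proposition is a test of Wiener type for sets which fill half of many of the sets $F_j$.

\begin{proposition}[Wiener test]\label{prop:wiener}
Let $u\geq0$ be $p$-superharmonic with $\inf u=0$. Let $J$ be the set of all $j$ such that $u\geq\frac12$ on at least half of $F_j$. Then
\[ \sum_{j\in J}\eta_j^{1/(p-1)}<\infty. \]
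\end{proposition}
\begin{proof}
The numbers $m_j:=\min\{u(y):y\in S_{2^j}\}$ decrease to zero. Fix $j\in J$ and write $k=2^j$ and $L=L_k$. Disregarding finitely many $j$, we may assume that $m_j+1/L\leq\frac14$. Let $x$ minimize $u(y)+|y|_k/L$ over $y\in B_k$. Comparing with the points of $S_k$, we find
\[ u(x)+\frac{|x|_k}{L}\leq m_j+\frac1L\leq\frac14. \]
In particular, $|x|_k<L$. We now estimate $\Delta_pu(x)$ from above.

If $s\in\supp\mu_i$ with $i<j$, then $s\in S_k$ and $xs\in B_k$. The minimality of $x$ gives $u(x)-u(xs)\leq1/L$.

If $s\in\supp\mu_i$ with $i\geq j$, then $s\in A_l$ for some $k\leq l<2^{i+1}$. Hence $xs\in B_lA_l\subseteq S_{2^{i+1}}$, and
\[ u(x)-u(xs)\leq m_j-m_{i+1}+1/L. \]

Finally, by \eqref{eq:folner} and since $j\in J$, at least a quarter of the elements $s\in F_j$ satisfy $u(xs)\geq\frac12$. They carry $\mu_j$-mass at least $2^{-j-3}\eta_j$, and for them $u(x)-u(xs)\leq-\frac14$.

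Since $\Delta_pu(x)\geq0$, these three estimates yield
\begin{equation}\label{eq:wiener}
2^{-j-3}4^{1-p}\eta_j\leq6L^{1-p}+3\sum_{i\geq j}2^{-i}\Big(m_j-m_{i+1}+\frac1L\Big)^{p-1}.
\end{equation}
Define $\theta\in(0,1)$ by $\theta^{p-1}=\frac23$, and set
\[ D_j:=\sum_{l\geq j}\theta^{l-j}(m_l-m_{l+1}),\qquad\text{so that}\qquad\sum_{j\geq0}D_j\leq\frac{m_0}{1-\theta}. \]
For $i\geq j$, we have $m_j-m_{i+1}\leq\theta^{j-i}D_j$. Therefore, the sum in \eqref{eq:wiener} is at most
\[ \sum_{i\geq j}2^{-i}\big(\tfrac32\big)^{i-j}\Big(D_j+\frac1L\Big)^{p-1}=4\cdot2^{-j}\Big(D_j+\frac1L\Big)^{p-1}. \]
Recalling that $L=2^{2^j}$, we conclude that
\[ \eta_j^{1/(p-1)}\leq C\Big(D_j+2^{j/(p-1)}\,2^{-2^j}\Big), \]
where $C$ depends only on $p$. The right-hand side is summable in $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Let $\mu$ be the normalization of \eqref{eq:mu}. If the series converges, then $\mu$ is not $p$-Liouville by Corollary~\ref{cor:nonconstant}.

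Conversely, let $u$ be a non-constant bounded $p$-harmonic function. We may assume that $\inf u=0$ and $\sup u=1$. For each $j$, one of the functions $u$ and $1-u$ is at least $\frac12$ on at least half of $F_j$. Applying Proposition~\ref{prop:wiener} to both functions shows that the series converges.

For the last claim, the choices
\[ \eta_j=(j+1)^{1-p_0}\qquad\text{and}\qquad\eta_j=\big((j+1)\log^2(j+3)\big)^{1-p_0} \]
make the series diverge exactly for $p\geq p_0$ and for $p>p_0$, respectively.
\end{proof}

\appendix
\section{Existence of Switching Elements}

For the reader's convenience, we prove the lemma from \cite{FHTV, EK} which was used above. We need Neumann's lemma \cite{Neu}: a group is not the union of finitely many cosets of subgroups of infinite index.

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Set $Z:=B^2$. It suffices to find $\sigma\notin B^3$ such that
\begin{equation}\label{eq:super}
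\sigma^{\pm1}y\,\sigma^{\pm1}\notin Z\qquad\text{for all }y\in Z\setminus\{e\}\text{ and all choices of signs.}
\end{equation}
Indeed, $\sigma\notin B^3$ gives (a), and (b) follows by applying \eqref{eq:super} to the identity $(\tau')^{-1}\big((a')^{-1}a\big)\tau=c'c^{-1}$.

Let $C(y)$ denote the centralizer of $y$, which has infinite index for $y\neq e$. By Neumann's lemma, there is $t\in Q$ with the following three properties:
\begin{itemize}
\item $t\notin B^5$;
\item $tyt^{-1}\notin Z^3$ for all $y\in Z^3\setminus\{e\}$;
\item $tz\notin C(y)$ for all $z\in Z$ and $y\in Z^2\setminus\{e\}$.
\end{itemize}

Suppose first that $(tz)^2=e$ for some $z\in Z$, and put $\sigma:=tz$. Then $\sigma\notin B^3$ and $\sigma=\sigma^{-1}$. For $y\in Z\setminus\{e\}$, we have $\sigma y\sigma^{-1}=t(zyz^{-1})t^{-1}\notin Z$, which proves \eqref{eq:super}.

Otherwise, put $\sigma:=t$. For opposite signs, \eqref{eq:super} follows from the second property. For equal signs, a violation of \eqref{eq:super} gives $tzt=z'$ with some $z,z'\in Z$. Then $(tz)^2=z'z$ belongs to $Z^2\setminus\{e\}$ and commutes with $tz$. This contradicts the third property.
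\end{proof}

\begin{thebibliography}{FHTV19}
\small

\bibitem[AL22]{AL} T.~Adamowicz and J.~G.~Llorente, \emph{The Liouville theorem for discrete symmetric averaging operators}, arXiv:2204.12295.

\bibitem[Bla55]{Bla} D.~Blackwell, \emph{On transient Markov processes with a countable number of states and stationary transition probabilities}, Ann. Math. Statist. 26 (1955), 654--658.

\bibitem[CD60]{CD} G.~Choquet and J.~Deny, \emph{Sur l'\'equation de convolution $\mu=\mu*\sigma$}, C. R. Acad. Sci. Paris 250 (1960), 799--801.

\bibitem[DM56]{DuM} A.~M.~Duguid and D.~H.~McLain, \emph{FC-nilpotent and FC-soluble groups}, Proc. Cambridge Philos. Soc. 52 (1956), 391--398.

\bibitem[DM61]{DyM} E.~B.~Dynkin and M.~B.~Malyutov, \emph{Random walk on groups with a finite number of generators}, Dokl. Akad. Nauk SSSR 137 (1961), 1042--1045.

\bibitem[EK23]{EK} A.~Erschler and V.~A.~Kaimanovich, \emph{Arboreal structures on groups and the associated boundaries}, Geom. Funct. Anal. 33 (2023), 694--748.

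\bibitem[Fis23]{Fis} F.~Fischer, \emph{A non-local quasi-linear ground state representation and criticality theory}, Calc. Var. Partial Differential Equations 62 (2023), Paper No. 163.

\bibitem[FF26]{FoF} B.~Forghani and J.~Frisch, \emph{Non-stability of Liouville measures under convex combinations}, arXiv:2602.01318.

\bibitem[FS08]{FS} R.~L.~Frank and R.~Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008), 3407--3430.

\bibitem[FHTV19]{FHTV} J.~Frisch, Y.~Hartman, O.~Tamuz and P.~Vahidi Ferdowsi, \emph{Choquet--Deny groups and the infinite conjugacy class property}, Ann. of Math. (2) 190 (2019), 307--320.

\bibitem[Hao26]{Hao} L.~Hao, \emph{A Wiener criterion at infinity for $p$-massiveness on weighted graphs}, arXiv:2603.28358.

\bibitem[HS97]{HS} I.~Holopainen and P.~M.~Soardi, \emph{A strong Liouville theorem for $p$-harmonic functions on graphs}, Ann. Acad. Sci. Fenn. Math. 22 (1997), 205--226.

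\bibitem[Jaw04]{Jaw} W.~Jaworski, \emph{Countable amenable identity excluding groups}, Canad. Math. Bull. 47 (2004), 215--228.

\bibitem[KV83]{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem[LZ98]{LZ} V.~Lin and M.~Zaidenberg, \emph{Liouville and Carath\'eodory coverings in Riemannian and complex geometry}, Amer. Math. Soc. Transl. Ser. 2, 184 (1998), 111--130.

\bibitem[LS84]{LS} T.~Lyons and D.~Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984), 299--323.

\bibitem[Mar66]{Mar} G.~A.~Margulis, \emph{Positive harmonic functions on nilpotent groups}, Soviet Math. Dokl. 7 (1966), 241--244.

\bibitem[McL56]{McL} D.~H.~McLain, \emph{Remarks on the upper central series of a group}, Proc. Glasgow Math. Assoc. 3 (1956), 38--44.

\bibitem[Neu54]{Neu} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. 29 (1954), 236--248.

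\bibitem[Ros81]{Ros} J.~Rosenblatt, \emph{Ergodic and mixing random walks on locally compact groups}, Math. Ann. 257 (1981), 31--42.

\end{thebibliography}
\end{document}
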